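\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{remark}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\gC}{\mathfrak{g}_{\mathbb{C}}}
\newcommand{\GC}{G_{\mathbb{C}}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\lf}{\mathfrak{l}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\kf}{\mathfrak{k}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\Heis}{Heis}
\DeclareMathOperator{\Exp}{Exp}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

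\title[Homogeneous Stein manifolds]{Homogeneous Stein manifolds and Hasegawa's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every Stein manifold homogeneous under a real Lie group is the product of a homogeneous bounded domain and a homogeneous space of a complex Lie group. We determine which left invariant complex structures on simply connected solvable Lie groups are Stein, and disprove Hasegawa's conjecture that all of them are when the group is unimodular.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Hasegawa \cite{Has10} conjectured that a simply connected Lie group with a left invariant complex structure is biholomorphic to $\C^n$ if it is nilpotent, and is Stein if it is solvable and unimodular. The nilpotent conjecture was recently proved by Hasegawa, Rollenske, Sillari, Tomassini and Wehler \cite{HRSTW}, after Kanda \cite{Kanda} treated nilpotent complex structures. The solvable conjecture is left open in \cite{HRSTW}. We will show that it is false, and replace it by an exact criterion.

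\begin{theorem}\label{thm:main}
Let $G$ be a simply connected solvable Lie group of real dimension $2n$ with a left invariant complex structure. For $\xi\in\g^{1,0}$, let $\beta(\xi)$ be the trace of the linear map
\[
\zeta\in\g^{1,0}\longmapsto\bigl[\xi,[\bar\xi,\zeta]^{0,1}\bigr]^{1,0}\in\g^{1,0}.
\]
The following are equivalent:
\begin{enumerate}
\item $G$ is a Stein manifold,
\item the Hermitian form $\beta$ is positive semidefinite,
\item $G$ is biholomorphic to $D\times\C^k$ for a homogeneous bounded domain $D$.
\end{enumerate}
When they hold, the dimension of $D$ is the rank of $\beta$. For every $n\ge3$, there is such a group which has a cocompact lattice, hence is unimodular, and is not Stein.
\end{theorem}

In particular, a compact complex solvmanifold $\Gamma\backslash G$ has Stein universal covering space just when its invariant Chern--Ricci form is nonpositive (remark~\ref{rem:Ricci}).

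The main step is a splitting theorem for all homogeneous Stein manifolds, solvable or not (theorem~\ref{thm:split}). The closest earlier results concern homogeneous manifolds which are bounded domains \cite{VGPS}, are hyperbolic \cite{Nakajima}, carry an invariant K\"ahler metric \cite{DN}, or have dimension two or three \cite{OR,Win95}. Winkelmann \cite{Win90} studied the Kobayashi pseudodistance of homogeneous manifolds. Nakamura \cite{Nakamura} found deformations of solvmanifolds whose universal covering spaces are not Stein, but those complex structures are not left invariant \cite{Has10}.

Our argument has some resemblance to McKay's study of Lie's exotic surfaces \cite{McKay}. There one develops a manifold into a complex homogeneous space whose group shears a family of complex lines. One then extracts invariant functions from the developing map, and a Liouville theorem forces them to be constant. We have no compactness, so we apply Liouville theorems to radii of convergence (lemmas~\ref{lem:propagate} and~\ref{lem:metric}) and to polynomials on the sheared lines (lemma~\ref{lem:fibre}). Plurisubharmonicity of the time of existence of a flow on a Stein manifold goes back to Hartogs, and was used to complexify real flows by Forstneri\v{c} \cite{Forstneric}.

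\section{Definitions}

\subsection{Homogeneous complex manifolds}\label{sub:homog}

All manifolds are connected, and a point counts as a bounded domain. A complex manifold $X$ is \emph{homogeneous} under a connected real Lie group $G$ if $G$ acts transitively on $X$ by biholomorphisms. We can assume that $G$ is simply connected. Write $\g$ for its Lie algebra and $\GC$ for the simply connected complex Lie group with Lie algebra $\gC$. Each $\xi\in\gC$ gives a holomorphic vector field $\xi_X$ on $X$. Pick a point $x_0\in X$ and let
\[
\q=\{\xi\in\gC : \xi_X(x_0)=0\}.
\]
Transitivity gives $\g+\q=\gC$. If $X=G$ with a left invariant complex structure and $x_0=1$, then $\q=\g^{0,1}$.

An \emph{entire curve} is a holomorphic map from $\C$. We often use Grauert's theorem \cite{Grauert} that a holomorphic principal bundle over a contractible Stein manifold is holomorphically trivial.

\subsection{The developing map of a solvable group}\label{sub:dev}

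In a simply connected solvable complex Lie group, every connected complex subgroup is closed and simply connected, and the quotient by it is biholomorphic to some $\C^k$ \cite{HO,Snow}.

Suppose that $G$ is as in theorem~\ref{thm:main}. Let $Q\subset\GC$ be the connected subgroup with Lie algebra $\q$, let $Z=\GC/Q\cong\C^n$, and let $o=1\cdot Q$. The \emph{developing map} $a\in G\mapsto ao\in Z$ is a local biholomorphism \cite{Snow}. It is a covering map onto the open orbit $\Omega=Go$.

\subsection{\texorpdfstring{The definition of $\Delta$}{The definition of Delta}}

Keep the notation of section~\ref{sub:dev}.

\begin{definition}
Pick a generator $\sigma$ of $\Lambda^n\q$. Define a real analytic function $\Delta\colon\GC\to\R$ by
\[
\Ad(g)\sigma\wedge\overline{\Ad(g)\sigma}=\Delta(g)\,\sigma\wedge\bar\sigma .
\]
\end{definition}

Then $\Delta(1)=1$ and
\begin{equation}\label{eq:semi}
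\Delta(agq)=\det\Ad(a)\,\bigl|\det\Ad(q)|_{\q}\bigr|^2\,\Delta(g),\qquad a\in G,\ q\in Q.
\end{equation}
Moreover $\Delta(g)\neq0$ just when $\g+\Ad(g)\q=\gC$, that is, when the $G$-orbit of $go$ is open. So $GQ$ is the component of $\{\Delta\ne0\}$ containing $1$, and $\Delta>0$ on it. By \eqref{eq:semi}, the form
\[
\omega=-i\partial\bar\partial\log\Delta
\]
on $GQ$ is pulled back from a $G$-invariant form on $\Omega$. We write $\omega$ also for that form and for its pullback to $G$.

\begin{lemma}\label{lem:beta}
The Hermitian form of $\omega$ at $o$ is $\beta$.
\end{lemma}
\begin{proof}
Take $\xi\in\g^{1,0}$. For small $t\in\C$, the subspace $\Ad(\exp t\xi)\q$ is the graph of a map $A(t)\colon\q\to\g^{1,0}$, holomorphic in $t$. We have $A(t)=tA+O(t^2)$, where $A\eta=[\xi,\eta]^{1,0}$. So
\[
\Delta(\exp t\xi)=|c(t)|^2\det\bigl(1-A(t)\overline{A(t)}\bigr)
\]
with $c$ holomorphic and nonzero. Hence $-\partial_t\partial_{\bar t}\log\Delta(\exp t\xi)$ equals $\tr A\bar A=\beta(\xi)$ at $t=0$.
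\end{proof}

\begin{remark}\label{rem:Ricci}
Let $s\colon Z\to\GC$ be a holomorphic section. Up to the squared modulus of a nowhere zero holomorphic function, $\Delta\circ s$ is the real determinant of the vector fields on $Z$ given by a basis of $\g$. So its reciprocal is the density of right Haar measure. If $G$ is unimodular, $-\omega$ is therefore the Chern--Ricci form of any left invariant Hermitian metric, and $\beta$ is a multiple of Koszul's canonical form \cite{Koszul}.
\end{remark}

\subsection{Siegel domains}\label{sub:Siegel}

A \emph{Siegel domain} is a set
\[
D=\{(z,w)\in\C^r\times\C^s : \Im z-h(w,w)\in V\}.
\]
Here $V\subset\R^r$ is an open convex cone containing no line, and $h$ is a $\C^r$-valued Hermitian form with $h(w,w)\in\overline V\setminus\{0\}$ for $w\ne0$. It is convex and biholomorphic to a bounded domain. Among its automorphisms are the \emph{dilations} $(z,w)\mapsto(t^2z,tw)$, $t>0$, and the \emph{Heisenberg translations}
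\[
(z,w)\mapsto\bigl(z+a+2ih(w,c)+ih(c,c),\,w+c\bigr),\qquad a\in\R^r,\ c\in\C^s.
\]
We will use two classical results.
\begin{itemize}
\item[(N)] A Kobayashi hyperbolic complex manifold which is homogeneous is biholomorphic to a Siegel domain \cite{Nakajima}.
\item[(V)] Let $D$ be a homogeneous bounded domain. The adjoint representation identifies $\operatorname{Aut}(D)^0$ with the identity component of a real linear algebraic group. The stabilizers of points are its maximal compact subgroups. Every maximal connected triangular subgroup $S$ acts simply transitively, and $D$ has a realization as a Siegel domain in which $S$ contains the dilations and the Heisenberg translations \cite{VGPS,Kaneyuki}.
\end{itemize}

\section{Statements of the theorems}

Besides theorem~\ref{thm:main}, we will prove the following.

\begin{theorem}\label{thm:split}
Let $X$ be a Stein manifold, homogeneous under a connected real Lie group $G$. Then $X$ is biholomorphic to $D\times F$, where $D$ is a homogeneous bounded domain and $F$ is a Stein manifold on which a complex Lie group acts holomorphically and transitively. The action of $G$ descends to $D$. If $G$ is solvable and $X$ is simply connected, then $F\cong\C^k$.
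\end{theorem}

\begin{theorem}\label{thm:three}
There is a compact solvmanifold of complex dimension $3$, with left invariant complex structure, on whose universal covering space the holomorphic functions do not separate points.
\end{theorem}

In complex dimension $2$ the universal covering space of such a solvmanifold is always Stein \cite{Has05}, so this dimension is the least possible.

\begin{theorem}\label{thm:five}
There is a compact solvmanifold with two left invariant complex structures, of complex dimension $5$, with the following universal covering spaces. The first is the product of $\C^3$ with the ball in $\C^2$. The second is a contractible domain in $\C^5$ which is not pseudoconvex.
\end{theorem}

\section{Nakamura's group and a totally real plane}

\begin{example}\label{ex:three}
Let $G=\C^3$ with the group law
\[
(t,a,b)(t',a',b')=(t+t',\,a+e^ta',\,b+e^{-t}b').
\]
Let $\lambda=(3+\sqrt5)/2$. Write $x\mapsto x^*$ for Galois conjugation of $\Z[\lambda]$, so that $\lambda^*=\lambda^{-1}$. The elements with
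\[
t\in\Z\log\lambda+2\pi i\Z,\qquad (a,b)=(x+iy,\,x^*+iy^*),\quad x,y\in\Z[\lambda],
\]
form a cocompact lattice $\Gamma$, as in \cite{Nakamura}.

We regard $G$ as a real Lie group and let it act on $\C^3$ by the biholomorphisms
\[
(t,a,b)(z_1,z_2,w)=\bigl(e^tz_1+a,\ e^{\bar t}z_2+\bar a,\ e^{-t}w+b\bigr).
\]
The orbit map of $(1,0,0)$ is $(t,a,b)\mapsto(e^t+a,\bar a,b)$. It is the universal covering of $\{z_1\ne\bar z_2\}\subset\C^3$. Pulling back by it, we get a left invariant complex structure on $G$. The factor $\{z_1\ne\bar z_2\}\subset\C^2$ is the homogeneous surface $\C^2\setminus\R^2$ of \cite{OR}. The variable $w$ serves to make the group unimodular.
\end{example}

\begin{proposition}\label{prop:three}
In example~\ref{ex:three}, every holomorphic function on $G$ is the pullback of an entire function on $\C^3$.
\end{proposition}
\begin{proof}
Write $z_1=u_1+iu_2$ and $z_2=u_1-iu_2$. On the image of $(t,a,b)$ we have
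\[
e^t=z_1-\bar z_2=2i(\Im u_1+i\Im u_2).
\]
So for each $c\in\R$, the set $c<\Im t<c+3\pi/2$ maps biholomorphically onto $T_c\times\C$, where $T_c$ is the tube over a plane sector of angle $3\pi/2$. The convex hull of the sector is the whole plane. By Bochner's tube theorem, a holomorphic function on this set is the pullback of an entire function. The sets for nearby values of $c$ overlap, so the entire function does not depend on $c$.
\end{proof}

No holomorphic function separates $(0,0,0)$ from $(2\pi i,0,0)$, which proves theorem~\ref{thm:three}. In this example Haar measure has density $|z_1-\bar z_2|^{-2}$, and $\beta$ has one positive and one negative direction.

\section{The Heisenberg group and Kodaira's shears}

\begin{example}\label{ex:five}
For a commutative ring $R$, let $\Heis(R)=R^3$ with the group law
\[
(a,b,c)(a',b',c')=(a+a',\,b+b',\,c+c'+ab'-ba').
\]
Each unit $u\in R$ gives an automorphism $d_u(a,b,c)=(ua,ub,u^2c)$. The group $\Heis(\R)$ acts on $\C^2$ by
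\[
(z,w)\mapsto\bigl(z+v,\ w+2i\bar vz+i|v|^2-2c\bigr),\qquad v=a+ib.
\]
These shears lie in the exotic group $G_{2[0]}$ on which Kodaira surfaces are modelled in \cite{McKay}. They act simply transitively on each level set of $\rho=\Im w-|z|^2$.

To obtain a lattice we use a cubic unit, as Inoue does \cite{Inoue}. Let $\theta>1$ be the real root of $x^3-x-1$ and $\eta$ a nonreal root. Fix a logarithm of $\eta$. Let
\[
G=\R\ltimes\bigl(\Heis(\R)\times\Heis(\C)\bigr),
\]
where $t\in\R$ acts by $d_{\theta^t}\times d_{\eta^t}$. The ring $\Z[\theta]$ is a lattice in $\R\times\C$ and $\theta$ is a unit in it. So $\Gamma=\Z\ltimes\Heis(\Z[\theta])$ is a cocompact lattice in $G$.

Let $G$ act on $\C^2\times\Heis(\C)=\C^5$ as follows. The group $\Heis(\R)$ acts on $\C^2$ as above, and $\Heis(\C)$ acts on itself by left translation. The element $t$ acts by $(\theta^tz,\theta^{2t}w)$ on $\C^2$ and by $d_{\eta^t}$ on $\Heis(\C)$.
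\end{example}

\begin{proof}[Proof of theorem~\ref{thm:five}]
The element $t$ multiplies $\rho$ by $\theta^{2t}$. So $G$ acts simply transitively on each of $\{\rho>0\}\times\C^3$ and $\{\rho<0\}\times\C^3$. This gives two left invariant complex structures on $\Gamma\backslash G$. The domain $\{\rho>0\}$ is biholomorphic to the ball. The domain $\{\rho<0\}$ lies on the other side of the same strictly pseudoconvex hypersurface, so it is not pseudoconvex.
\end{proof}

\begin{remark}
Replace $\Heis(\C)$ by $\C$, with $t$ acting as $\theta^{-2t}$. We get a unimodular group of real dimension $6$, all of whose adjoint eigenvalues are real, acting simply transitively on $\{\rho<0\}\times\C$. So the conjecture also fails for completely solvable groups.
\end{remark}

\section{Entire curves in homogeneous Stein manifolds}\label{sec:curves}

In this section and the next, $X$ is a Stein manifold homogeneous under a simply connected real Lie group $G$, which need not be solvable. We use the notation of section~\ref{sub:homog}. Write $\xi^R$ and $\xi^L$ for the right and left invariant vector fields on $\GC$ given by $\xi\in\gC$.

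Following Palais \cite{Palais}, consider the holomorphic foliation of $\GC\times X$ spanned by the vector fields $(\xi^R,\xi_X)$. Let $B$ be the universal covering space of the leaf through $(1,x_0)$, with a base point $b$ above $(1,x_0)$. The two projections give a local biholomorphism and a holomorphic submersion
\[
\pi\colon B\to\GC,\qquad \ev\colon B\to X.
\]
The diagonal action of $G$ preserves each leaf, so $G$ acts on $B$, and both maps are equivariant.

Right translations of $\GC$ permute the leaves. For $\eta\in\q$ the curve $(\exp t\eta,x_0)$ lies in our leaf, so right translation by $\exp t\eta$ preserves that leaf. Hence the simply connected group $\tilde Q$ with Lie algebra $\q$ acts on $B$ on the right, commuting with $G$ and preserving $\ev$. Counting dimensions, its orbits are open in the fibers of $\ev$. Since $G$ is transitive on $X$, all orbits of $G\times\tilde Q$ are open. So $G\times\tilde Q$ acts transitively on $B$.

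\begin{lemma}\label{lem:Hartogs}
Let $U$ be a complex manifold, $\Phi\colon U\times\C\to\GC$ a holomorphic map, and $\phi\colon U\to B$ a holomorphic lift of $\Phi(\cdot,0)$. Let $r(u)\in(0,\infty]$ be the radius of the largest disk about $0$ on which $\Phi(u,\cdot)$ has a lift to $B$ taking the value $\phi(u)$ at $0$. Then these lifts define a holomorphic map on the open set $|\zeta|<r(u)$, and $-\log r$ is plurisubharmonic or identically $-\infty$.
\end{lemma}
\begin{proof}
Since $\pi$ is a local biholomorphism, a lift over a compact disk in $\{u\}\times\C$ extends to a neighborhood of that disk. So $r$ is lower semicontinuous, and the lifts form a holomorphic map $\tilde\Phi$.

Embed $X$ as a closed submanifold of $\C^N$ and expand
\[
\ev\tilde\Phi(u,\zeta)=\sum_k a_k(u)\zeta^k,
\]
with each $a_k$ holomorphic on $U$. The series converges for $|\zeta|<r(u)$. Conversely, suppose that it converges on some disk. By the identity theorem, its sum lies in $X$, and together with $\Phi(u,\cdot)$ it defines a disk in $\GC\times X$ tangent to the foliation. That disk lies in our leaf, so it lifts to $B$. Therefore
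\[
-\log r(u)=\limsup_k\frac1k\log|a_k(u)|.
\]
The functions on the right are plurisubharmonic or identically $-\infty$, and are locally uniformly bounded above by Cauchy's estimates. By Fatou's lemma, the upper semicontinuous function $-\log r$ satisfies the submean inequality.
\end{proof}

\begin{definition}
Let $\mathcal P$ be the group of biholomorphisms of $B$ which cover right translations of $\GC$. We let it act on the right. Let $P$ be its identity component.
\end{definition}

The group $\mathcal P$ is the automorphism group of the parallelism of $B$ by the vector fields $\xi^R$. So it is a Lie group acting freely, with closed embedded orbits \cite[theorem I.3.2]{Kobayashi}. It acts properly, being a closed group of isometries of a Riemannian metric. It commutes with $G$. Its Lie algebra is the real subalgebra
\[
\p=\{\xi\in\gC : \xi^L\text{ is complete on }B\text{ in real time}\},
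\]
which contains $\q$.

\begin{lemma}\label{lem:propagate}
Every entire curve $f\colon\C\to B$ lies in one orbit of $P$. If $\pi f(\zeta)=\exp\zeta\xi$, then $\C\xi\subset\p$.
\end{lemma}
\begin{proof}
Let $\gamma(\zeta)=(\pi f(0))^{-1}\pi f(\zeta)$. Apply lemma~\ref{lem:Hartogs} to $U=B$, $\phi(u)=u$ and $\Phi(u,\zeta)=\pi(u)\gamma(\zeta)$. If $u=af(0)$ with $a\in G$, then $af$ is a lift, so $r(u)=\infty$. In suitable local coordinates, the orbit $Gf(0)$ contains an open piece of $\g\subset\gC$, so it is not pluripolar. Hence $r=\infty$ everywhere.

We obtain holomorphic maps $R_\zeta\colon B\to B$ covering right translation by $\gamma(\zeta)$, with $R_\zeta f(0)=f(\zeta)$. The same construction for the curve $\zeta'\mapsto f(\zeta-\zeta')$ gives a map covering right translation by $\gamma(\zeta)^{-1}$ and taking $f(\zeta)$ to $f(0)$. Its two compositions with $R_\zeta$ cover the identity and have fixed points, so both are the identity. Thus $R_\zeta\in\mathcal P$, and by continuity $R_\zeta\in P$. If $\gamma(\zeta)=\exp\zeta\xi$, then $R_\zeta$ is the flow of $\xi^L$ in complex time.
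\end{proof}

\begin{lemma}\label{lem:complex}
The subalgebra $\p\subset\gC$ is complex.
\end{lemma}
\begin{proof}
The complex subalgebra $\p_0=\p\cap i\p$ contains $\q$ and is an ideal of $\p$. Take $\xi\in\p$. Then $\m=\C\xi+\p_0$ is a complex subalgebra with ideal $\p_0$. Since $\g+\q=\gC$, we have $\m=(\m\cap\g)+\p_0$.

Let $M\subset\GC$, $K\subset G$ and $P_0\subset P$ be the connected Lie subgroups with Lie algebras $\m$, $\m\cap\g$ and $\p_0$. Let $M_b$ be the leaf through $b$ of the foliation of $B$ spanned by the vector fields $\eta^L$, $\eta\in\m$. The group $K\times P_0$ acts on $M_b$ and on $M$. All of its orbits there are open, because $(\m\cap\g)+\Ad(g)\p_0=\m$ for $g\in M$.

So $\pi\colon M_b\to M$ is an equivariant local diffeomorphism of homogeneous spaces, hence a covering map. The curve $\exp\zeta\xi$ therefore lifts to an entire curve in $B$. By lemma~\ref{lem:propagate}, $i\xi\in\p$.
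\end{proof}

So $P$ is a complex Lie group acting holomorphically, and
\[
B\to Y=B/P
\]
is a holomorphic principal bundle. The complex manifold $Y$ is simply connected and homogeneous under $G$.

\begin{lemma}\label{lem:Brody}
Every entire curve in $Y$ is constant.
\end{lemma}
\begin{proof}
It lifts to $B$ by Grauert's theorem. Apply lemma~\ref{lem:propagate}.
\end{proof}

\section{Splitting off the bounded domain}

\begin{lemma}\label{lem:metric}
The manifold $Y$ has a $G$-invariant Hermitian metric.
\end{lemma}
\begin{proof}
Let $L\subset G$ be the stabilizer of the image of $b$ in $Y$. It is connected, since $Y$ is simply connected. Its Lie algebra is $\lf=\g\cap\p$, and it acts on the tangent space $\gC/\p$ by the adjoint representation.

Take $y\in\lf$. Write $\ad y=E+T$, where $E$ acts as $i\Im\mu$ on the generalized eigenspace in $\gC$ of each eigenvalue $\mu$. Then $E$ and $T$ are derivations of $\g$. They are complex polynomials in $\ad y$, so they preserve $\p$. The eigenvalues of $T$ are real. We claim that $T$ acts as zero on $\gC/\p$.

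Let $\tilde P$ be the universal covering group of $P$. The group $G\times\tilde P$ acts transitively on the simply connected manifold $B$. So the stabilizer of $b$ is connected, and its Lie algebra is the diagonal copy of $\lf$. For real $t$, the automorphism $e^{tT}$ of $G\times\tilde P$ preserves this stabilizer. It therefore induces a biholomorphism of $B$ which fixes $b$ and covers the automorphism $e^{tT}$ of $\GC$.

Apply lemma~\ref{lem:Hartogs} to $U=\gC$, $\phi=b$ and $\Phi(\xi,\zeta)=\exp\zeta\xi$. Let $\nu=1/r$. Then $\log\nu$ is plurisubharmonic or identically $-\infty$, and $\nu(\xi)\le C|\xi|$ for some constant $C$. Evaluating the lift at $\zeta=1$ gives a holomorphic map
\[
\Exp\colon\{\nu<1\}\to B.
\]
By the last paragraph, $\nu(e^{tT}\xi)=\nu(\xi)$ for real $t$.

Fix $\xi$. The function $t\in\C\mapsto\log\nu(e^{tT}\xi)$ is subharmonic or identically $-\infty$, and depends only on $\tau=\Im t$. So it is convex in $\tau$, unless it is identically $-\infty$. Since $T$ has real eigenvalues, $e^{i\tau T}$ grows at most polynomially, so our function is bounded above by $C'\log(2+|\tau|)$. A convex function on $\R$ with such a bound is constant.

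Hence if $\nu(\xi)<1$, then $t\mapsto\Exp(e^{tT}\xi)$ is an entire curve in $B$. Its image in $Y$ is constant. Differentiating in $\xi$ at $0$, we find that $e^{tT}$ acts as the identity on $\gC/\p$. This proves the claim.

So each element of $\lf$ acts on $\gC/\p$ diagonalizably, with imaginary eigenvalues. On the image of $\lf$ in $\mathfrak{gl}(\gC/\p)$, the invariant form $\Re\tr(yy')$ is then negative definite. That image is therefore the sum of its center and a compact semisimple ideal. The center is simultaneously diagonalizable with imaginary eigenvalues. So $L$ has relatively compact image in $\operatorname{GL}(\gC/\p)$, and preserves a positive definite Hermitian form.
\end{proof}

\begin{proof}[Proof of theorem~\ref{thm:split}]
The invariant metric on $Y$ is complete, by homogeneity. Suppose that $Y$ is not hyperbolic. Then there are holomorphic maps of the unit disk to $Y$ with arbitrarily large derivative at $0$. Brody's reparameterization lemma \cite{Brody} gives maps $f_j$ of disks of radii $r_j\to\infty$ with
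\[
|f_j'(0)|=1,\qquad |f_j'(\zeta)|\le\frac{r_j^2}{r_j^2-|\zeta|^2}.
\]
Moving them by $G$, we can assume that all $f_j(0)$ are equal. A subsequence converges to a nonconstant entire curve, contradicting lemma~\ref{lem:Brody}.

So $Y$ is hyperbolic. By (N) it is biholomorphic to a homogeneous bounded domain $D$, and is contractible and Stein. The manifold $B/\mathcal P$ is covered by $Y$ with covering group $\mathcal P/P$, so it is also hyperbolic and homogeneous. By (N) it is simply connected. Hence $\mathcal P=P$.

Let $Q'\subset P$ be the closed complex subgroup of elements preserving $\ev$. Take $u,u'\in B$ with the same image $x\in X$. Right translation by $\pi(u)^{-1}\pi(u')$ on $\GC\times X$ takes $(\pi(u),x)$ to $(\pi(u'),x)$, so it preserves our leaf. It lifts to an element of $Q'$ taking $u$ to $u'$. Therefore $X=B/Q'$.

By Grauert's theorem $B\cong D\times P$ as principal bundles, so
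\[
X\cong D\times P/Q'.
\]
The factor $F=P/Q'$ is Stein, being a closed submanifold of $X$. If $G$ is solvable then so is $P$. If in addition $X$ is simply connected, then $F$ is the quotient of $\tilde P$ by a connected complex subgroup, so $F\cong\C^k$.
\end{proof}

\section{\texorpdfstring{$\Delta$ and Stein solvable groups}{Delta and Stein solvable groups}}

In this section $G$ is as in theorem~\ref{thm:main}, and we assume that $X=G$ is Stein. We have $\pi(B)=GQ$. The group $P$ covers the connected subgroup of $\GC$ with Lie algebra $\p$. That subgroup is simply connected, so we identify the two. Then
\[
Q\subset P\subset GQ.
\]
The map $\pi$ induces a $G$-equivariant local biholomorphism $\varphi\colon D\to\GC/P$.

By Lie's theorem, $\ad\xi$ is nilpotent for $\xi\in[\gC,\gC]$. So for any $\xi_1,\dots,\xi_d\in[\gC,\gC]$, the function
\begin{equation}\label{eq:poly}
\Delta\bigl(\exp(t_1\xi_1)\cdots\exp(t_d\xi_d)\bigr)
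\end{equation}
is a polynomial in the $t_j$ and $\bar t_j$.

\begin{lemma}\label{lem:fibre}
The function $\log\Delta$ restricts to a homomorphism $P\to\R$. The form $\omega$ on $G$ is the pullback of a $G$-invariant form $\omega_D$ on $D$.
\end{lemma}
\begin{proof}
Let $L\subset G$ be the connected subgroup with Lie algebra $\lf=\g\cap\p$. Let $L\times Q$ act on $P$ by $p\mapsto\ell pq^{-1}$. For $p\in P\subset GQ$ we have $\g+\Ad(p)\q=\gC$, and so $\lf+\Ad(p)\q=\p$. All orbits are thus open, and the action is transitive. By \eqref{eq:semi}, each element of $L\times Q$ multiplies $\Delta$ by a constant.

By Lie's theorem there are connected normal complex subgroups of $P$,
\[
1=N_0\subset N_1\subset\dots\subset N_m=[P,P],
\]
with each $N_j/N_{j-1}\cong\C$. Suppose that $\Delta|_P$ is constant on the cosets of $N_{j-1}$. By \eqref{eq:poly}, it induces a polynomial function on the line $N_j/N_{j-1}$. The stabilizer of this line in $L\times Q$ acts transitively on it, by the complex affine maps $c\mapsto(\ell c\ell^{-1})(\ell q^{-1})$.

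A connected Lie group of complex affine maps of $\C$, transitive on $\C$, contains all translations. Indeed, if its translations form a subspace of real dimension $0$ or $1$, then either it consists of those translations, or it preserves a point or a real line. So our polynomial is multiplied by a constant under every translation. Its terms of top degree show that this constant is $1$, so the polynomial is constant. Since $L\times Q$ permutes the cosets of $N_j$ transitively, $\Delta|_P$ is constant on each of them.

By induction, $\Delta|_P$ descends to the vector space $P/[P,P]$. There $L\times Q$ acts transitively by translations. So $\log\Delta$ is a real linear function on that space, and in particular is pluriharmonic.

For $g=aq\in GQ$ and $p\in P$, we now have
\[
\Delta(gp)=\det\Ad(a)\,\Delta(q)\Delta(p)=\Delta(g)\Delta(p).
\]
So $\omega$ descends to $GP/P$. Let $\omega_D$ be the pullback by $\varphi$.
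\end{proof}

\begin{lemma}\label{lem:translations}
The domain $D$ has a realization as a Siegel domain in which every constant vector field comes from an element of $[\gC,\gC]$.
\end{lemma}
\begin{proof}
Use (V). Let $H$ be the identity component of the Zariski closure of the image of $G$ in $\operatorname{Aut}(D)^0$. It is solvable, so $H=S\rtimes K$ with $S$ connected and triangular and $K$ a compact torus. Since $K$ fixes a point of $D$, the group $S$ is transitive. So $S$ is a maximal connected triangular subgroup, and we take the corresponding realization.

The derived algebra of a linear Lie algebra is unchanged by taking the Zariski closure \cite[section 7]{Borel}. So the image of $[\g,\g]$ contains the derived algebra of $S$. Taking brackets with the dilations, we see that it contains the generators
\[
a\cdot\partial_z,\qquad \chi_c=c\cdot\partial_w+2ih(w,c)\cdot\partial_z
\]
of the Heisenberg translations. Finally, $\chi_c-i\chi_{ic}=2c\cdot\partial_w$.
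\end{proof}

\begin{lemma}\label{lem:positive}
The form $\omega_D$ is positive semidefinite.
\end{lemma}
\begin{proof}
Realize $D\subset\C^d$ as in lemma~\ref{lem:translations}, with coordinates $x=(z,w)$. Let $x^0$ be the image of $b$. Pick $\xi_j\in[\gC,\gC]$ inducing $\partial/\partial x_j$, and let
\[
s(x)=\exp\bigl((x_1-x_1^0)\xi_1\bigr)\cdots\exp\bigl((x_d-x_d^0)\xi_d\bigr).
\]
The map $\varphi$ intertwines the vector fields of $\gC$. So $\varphi(x)=s(x)P$ near $x^0$, and hence on all of $D$. Thus $\delta=\Delta\circ s$ is positive on $D$, and
\[
\omega_D=-i\partial\bar\partial\log\delta .
\]
By \eqref{eq:poly}, $\delta$ is a polynomial in $x$ and $\bar x$.

Let $\mathcal F$ be the set of plurisubharmonic functions $v\not\equiv-\infty$ on $D$ with $v+\log\delta\le0$. We check that $\mathcal F$ is not empty. Pick a basis $\ell_1,\dots,\ell_r$ of real linear forms which are positive on $\overline V\setminus\{0\}$. On $D$ we have $\Im\ell_j(z)>\ell_j(h(w,w))\ge0$. So $|\ell_j(z)+i|\ge1$, and
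\[
1+|z|+|w|^2\le C\prod_j|\ell_j(z)+i|
\]
for some constant $C$. Hence $-m\sum_j\log|\ell_j(z)+i|-m$ lies in $\mathcal F$ for large $m$.

Let $v_0=\sup\mathcal F$. Since $\delta$ is continuous, the upper semicontinuous regularization of $v_0$ belongs to $\mathcal F$, so $v_0\in\mathcal F$. For $a\in G$, the function $a^*\log\delta-\log\delta$ is pluriharmonic, because $\omega_D$ is invariant. So
\[
v\mapsto a^*v+a^*\log\delta-\log\delta
\]
is an order preserving bijection of $\mathcal F$, and fixes $v_0$. This says that $v_0+\log\delta$ is $G$-invariant, hence a finite constant. Therefore $-\log\delta$ is plurisubharmonic.
\end{proof}

\begin{lemma}\label{lem:rank}
The form $\omega_D$ is nondegenerate.
\end{lemma}
\begin{proof}
Let $\kf\subset\g$ be the kernel of $\omega$. Since $\omega$ is closed, left invariant and of type $(1,1)$, $\kf$ is a subalgebra invariant under the complex structure. Let $K_\C\subset\GC$ be the connected subgroup with Lie algebra $\kf_\C$. Near $o$, its orbit is a leaf of the kernel of $\omega$. So near $1\in K_\C$ we have $\log\Delta=\Re f$, with $f$ holomorphic and $f(1)=0$.

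For $y\in\kf$, the derivative of $\log\Delta$ along the left action of $\exp ty$ is constant, by \eqref{eq:semi}. So the corresponding derivative of $f$ is holomorphic with constant real part, and is constant. Hence $df$ is right invariant, and $f$ extends to a homomorphism $K_\C\to\C$. By analytic continuation $\Delta=|e^f|$ on $K_\C$. In particular $\Delta$ has no zeros there, so $K_\C\subset GQ$.

For $y\in\kf$, the entire curve $\exp(\zeta y)o$ therefore lies in $\Omega$, and lifts to the covering space $G$. Its projection to the bounded domain $D$ is constant. So $\kf$ is tangent to the fiber of $G\to D$.
\end{proof}

\section{No other obstruction}

We can now prove theorem~\ref{thm:main}.

\begin{proof}
Theorem~\ref{thm:split} shows that (1) implies (3). Homogeneous bounded domains are Stein, so (3) implies (1). By lemmas~\ref{lem:beta}, \ref{lem:fibre} and~\ref{lem:positive}, (1) implies (2).

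Suppose (2). Pick a holomorphic section $s\colon Z\to\GC$, by Grauert's theorem, and let $\delta=\Delta\circ s$. This function is continuous on $Z=\C^n$, positive on $\Omega$, and zero on the boundary of $\Omega$. By lemma~\ref{lem:beta} and the invariance of $\omega$, the function $-\log\delta$ is plurisubharmonic on $\Omega$. So $\max(-\log\delta,|z|^2)$ is a plurisubharmonic exhaustion of $\Omega$, and $\Omega$ is Stein. Covering spaces of Stein manifolds are Stein \cite{Stein}, so (1) holds.

By lemma~\ref{lem:rank}, the bounded domain given by theorem~\ref{thm:split} has dimension equal to the rank of $\beta$. The same is true in any splitting $D\times\C^k$, since the fibers $\C^k$ are the common level sets of the bounded holomorphic functions.

Finally, take the product of the group in example~\ref{ex:three} with $\C^{n-3}$. It has a cocompact lattice, and it is not Stein by proposition~\ref{prop:three}.
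\end{proof}

\section{Conclusion}

Unimodularity does not make a solvable group with left invariant complex structure Stein, and neither does a cocompact lattice. The deciding condition is the sign of one Hermitian form, computed from the Lie bracket. The group is biholomorphic to $\C^n$ just when that form vanishes. For a nilpotent group, both characters in \eqref{eq:semi} are trivial, so $\beta=0$, and we recover the biholomorphism type found in \cite{HRSTW}.

For arbitrary Lie groups, theorem~\ref{thm:split} reduces the study of homogeneous Stein manifolds to two classical cases: bounded domains, and homogeneous spaces of complex Lie groups. In particular, a homogeneous Stein manifold whose bounded holomorphic functions are constant is homogeneous under a complex Lie group. We have not determined which bounded domains arise from solvable groups with lattices. Theorem~\ref{thm:five} shows that they need not be polydisks.

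\end{document}
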